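\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\dimo}[1][]{\noindent\textsc{Proof#1.}\ }
\newcommand{\fine}{\hfill\textsc{Q.E.D.}\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\n}{\mathfrak{n}}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Minimal Lagrangian surfaces and the mod 2 homology\\
of K\"ahler-Einstein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a compact K\"ahler-Einstein surface of positive or negative scalar
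curvature, we construct closed totally real surfaces along which the
canonical complex volume form is parallel. We deduce that
(a) every mod 2 homology class contains a connected, smoothly immersed
minimal Lagrangian surface, which answers a question of Schoen and Wolfson;
(b) in each class these surfaces can be chosen Hamiltonian stable and
equidistributed.
In particular, every K\"ahler-Einstein del Pezzo surface contains infinitely
many closed minimal Lagrangian surfaces.
\end{abstract}

\section{Introduction}

K\"ahler-Einstein manifolds contain many local minimal Lagrangian submanifolds
\cite{bryant}. The existence of closed ones is an old problem, already in
complex dimension 2 (see the introduction of \cite{lee}). Schoen and Wolfson
\cite{sw} attacked it by minimizing area among Lagrangian surfaces. Their
minimizers may have conical singularities, and then need not be minimal
\cite{wolfson}. The cones, however, do not minimize among non-orientable
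competitors. This led them to suggest \cite[\S1]{sw} that the $\Z_2$ homology
of any K\"ahler-Einstein surface can be represented by minimal Lagrangian cycles.

The Ricci-flat case has to be excluded. In a K3 surface a connected minimal
Lagrangian surface is calibrated, so it carries a non-zero integral class
annihilated by the K\"ahler class, and for a generic K\"ahler class there is none
(see \cite{lls} for this case). When the scalar curvature is not zero, the
known closed examples come from special situations: real structures
\cite{bryant}, group actions \cite{goldstein}, degenerations \cite{ruan,br},
locally symmetric metrics (for $\C\mathrm{P}^2$ see \cite{hk,hpo}), and, in
the negative case, deformations of these \cite{lee,lp}.

We start from the idea used by Ghigi \cite{ghigi} to study submanifolds with
equal K\"ahler angles. A totally real submanifold determines a unit section
of the canonical bundle, whose connection form $\gamma$ satisfies
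$d\gamma=\rho$. If $\rho$ is a non-zero multiple of the K\"ahler form, the
equation $\gamma=0$ forces the submanifold to be Lagrangian. In \cite{ghigi}
this gives a rigidity theorem, and Lotay and Pacini \cite{lp} use the same
form to deform a given minimal Lagrangian. Here we use it to prove existence.

We first describe a flat model in $\C^2$. Then we glue many small copies of it
into a closed totally real surface on which $\gamma$ is very small, and we
study the Laplacian of this surface. Finally we deform it until $\gamma$
vanishes, and obtain the following results.

\begin{teo}\label{I}
Let $(M,J,g)$ be a compact connected K\"ahler-Einstein surface of non-zero
scalar curvature. Then every class in $H_2(M,\Z_2)$ is represented by a smooth
minimal Lagrangian immersion of a closed connected surface.
\end{teo}

\begin{teo}\label{II}
Each class contains a sequence of such immersions which are Hamiltonian stable,
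whose areas tend to infinity, and whose tangent planes become equidistributed
in the bundle of Lagrangian planes of $M$.
\end{teo}

The positive case is the harder one, since the linearized equation has no
maximum principle. To our knowledge it was not known that every smooth cubic
surface contains even one closed minimal Lagrangian surface. Our surfaces are
non-orientable, and this is used in lemma \ref{spectrum}. They have large area,
and we make no claim about the minimizers of \cite{sw}.

The plan of assembling a closed surface from equidistributed pieces is inspired
by Kahn and Markovi\'c \cite{km}. Other borrowed arguments are credited where
they occur.

\section{Special Lagrangian surfaces in $\C^2$}

Let $\omega_0$ be the K\"ahler form of $\C^2$, let $\Omega_0=dz_1\wedge dz_2$,
and let $I$ be the orthogonal complex structure with K\"ahler form
$\Re\Omega_0$. On an $I$-complex line $\omega_0$ and $\Im\Omega_0$ vanish, and
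$\Omega_0$ is the area form. Put
$$\U_\pm=\{k\in \U(2):\det k=\pm1\}.$$
An element of $\U_\pm$ commutes or anticommutes with $I$, according to its
determinant.

\begin{lemma}\label{model}
There are a closed surface $S_0$ of odd negative Euler characteristic, a
homomorphism $\kappa:\pi_1S_0\to\U_\pm$, and a closed $\C^2$-valued 1-form
$\phi$ on the universal cover $\tilde S$, such that
\begin{itemize}
\item[(a)] $\det\kappa$ is the orientation character, $\kappa$ is not
injective, and its image contains a non-abelian free, hence dense, subgroup
of $\SU(2)$;
\item[(b)] $a^*\phi=\kappa(a)\phi$ for $a\in\pi_1S_0$;
\item[(c)] $\phi$ maps each tangent plane isomorphically onto an $I$-complex
line.
\end{itemize}
\end{lemma}
\dimo
Let $\hat S$ be the Fermat curve of degree 18. It has genus 136, gonality 17
and no real points. Its quotient $S_0$ by conjugation has
$\pi_1S_0=\langle e,a_j,b_j : e^2\prod_{1}^{68}[a_j,b_j]\rangle$.
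Let $\kappa$ send $e$ to $\operatorname{diag}(1,-1)$, send $a_1,a_2$ to elements
$k_1,k_2\in\SU(2)$, and send the other generators to 1. On $\hat S$ we get a
flat bundle $E$, which is holomorphic for $I$.

Suppose first that $k_1,k_2$ generate the standard quaternion group of order 8.
Then
\begin{equation}\label{vanish}
H^0\bigl(\hat S,E^*(z+\bar z)\bigr)=0\qquad\text{for all } z\in\hat S.
\end{equation}
Indeed, a section gives two meromorphic functions with at most 16 poles on a
connected 8-fold cover of $\hat S$. Gonality does not decrease in covers, so
these functions are constant, and they vanish by irreducibility. By
semicontinuity and compactness, \eqref{vanish} persists for nearby $k_1,k_2$.
We choose these to generate a free group of rank 2.

By Serre duality, a holomorphic $E$-valued 1-form can be prescribed arbitrarily
at $z$ and $\bar z$. Averaging under conjugation, we see that the forms which
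descend to $S_0$ take every value at $z$. The space of values has real
dimension 4, so by Sard's theorem a generic such form $\phi$ has no zeros.
\fine

We give $S_0$ and all its covers the metric $g_0$ induced by $\phi$.
Equivariant forms on $\tilde S$ are regarded as forms on $S_0$ with values in
flat orthogonal bundles. In this sense $\phi$ is harmonic.

Let $\hat\n=\bigoplus_{j\ge1}\n_j$ be the real graded Lie algebra generated by
$\n_1=\C^2$ with the relations $[\ii v,\ii w]=[v,w]$. The group $\U(2)$ acts on
it. Let $\n$ be the quotient by the terms of degree $\geq600$, let $N$ be the
corresponding simply connected nilpotent group, and put $G=N\rtimes\U_\pm$.
The next lemma is a case of the Kuranishi construction, compare \cite{gm}.

\begin{lemma}\label{flat}
There is an equivariant $\n$-valued 1-form $\A=\sum\A_j$ on $\tilde S$ such
that $d\A+\frac12[\A\wedge\A]=0$, $\A_1=\phi$, and $\A_j$ is coexact for
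$j\geq2$.
\end{lemma}
\dimo
By induction and Hodge theory, it is enough to show that
$\sum_{i}[\A_i\wedge\A_{j-i}]$ is exact. This means that its image under every
$\SU(2)$-invariant functional on $\n_j$ has integral zero on $\hat S$. For
$j=2$ such a functional is an invariant $(1,1)$-form on $\C^2$, hence a
multiple of $\omega_0$, and $\phi^*\omega_0=0$. For $j>2$ each term is a
parallel pairing of a coexact form with a coclosed one. Its integral vanishes,
because $\int *df\wedge\beta=-\int df\wedge*\beta=0$ when $d{*\beta}=0$.
\fine

Therefore there are a map $D:\tilde S\to N$ and a homomorphism
$\hol:\pi_1S_0\to G$ lifting $\kappa$, such that
\begin{equation}\label{dev}
D^{-1}dD=\A,\qquad D(az)=\hol(a)\,D(z)\,\kappa(a)^{-1}.
\end{equation}

\begin{lemma}\label{dense}
Let $\Gamma\subset\pi_1S_0$ have finite odd index, and fix finitely many
generators of $\hol(\Gamma)$. For every compact $U\subset G$ there is $C$ such
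that, for $0<t<1/2$, each element of $U$ lies within $t$ of a word of length
at most $C|\log t|^C$.
\end{lemma}
\dimo
We first show that $\hol(\Gamma)$ is dense. As $\Gamma$ contains
orientation-reversing elements, it is enough to consider the closure $H$ of
$\hol(\Gamma)\cap G^0$ in $G^0=N\rtimes\SU(2)$. The group $G^0$ is amenable,
hence so are $H$ and $H/H^0$. The image of $H$ in $\SU(2)$ contains a dense
non-abelian free group. So the image of $H^0$ is non-trivial and normal, that
is, all of $\SU(2)$. By the Levi-Malcev theorem we may assume, after a
conjugation, that $H=(H\cap N)\rtimes\SU(2)$.

If $H\cap N\subset[N,N]$, then $H$ has a fixed point in $N/[N,N]=\C^2$. Then
the harmonic form $\phi$ is exact on a finite cover of $S_0$, which is absurd.
So some $h\in H\cap N$ has non-zero image in $\C^2$. The elements
$khk^{-1}h^{-1}$, $k\in\SU(2)$, show that the Lie algebra of $H\cap N$ has
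non-zero image in $\C^2$. By irreducibility it maps onto $\C^2$, and therefore
equals $\n$.

The rest is the Solovay-Kitaev argument \cite{kitaev,kuperberg}. We may assume
that $U$ is a neighbourhood of 1. The Lie algebra of $G$ is perfect, so it has
a basis of $d$ brackets. An element within $t$ of 1 is then within
$O(t^{3/2})$ of a product of $d$ commutators of elements of size $O(t^{1/2})$.
Errors of size $t$ in these elements change the product by $O(t^{3/2})$. Thus,
if words of length $\ell$ are $t$-dense in $U$, words of length $(4d+1)\ell$
are $O(t^{3/2})$-dense. Start from a small $t$ and iterate.
\fine

\begin{lemma}\label{cover}
For every $m$ there is a connected covering $S\to S_0$ of odd degree, whose
fundamental group $\Gamma$ has a surface presentation with relation
$W_1W_2W_3W_4=1$, where
\begin{align*}
W_1&=e_1^2\cdots e_l^2\;y_1c_1y_1^{-1}c_1\prod_{j=1}^4[a_j,b_j], &
W_2&=y_2c_2y_2^{-1}c_2\prod_{j=5}^8[a_j,b_j],\\
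W_3&=[a_9,b_9][a_{10},b_{10}], &
W_4&=\prod_{j=11}^{10+m}[a_j,b_j],
\end{align*}
and all the $c_i,a_j,b_j$ lie in $\ker\hol$.
\end{lemma}
\dimo
Give $S_0$ a hyperbolic metric. The normal subgroup $\ker\kappa$ is
non-elementary, and $\hol$ maps it to a nilpotent group. So $\ker\hol$ is a
non-trivial normal subgroup, and the pairs of endpoints of its axes are dense
among all pairs of points at infinity.

Let $b$ represent a two-sided non-separating simple closed geodesic. Take an
arc at infinity disjoint from its translates under $\langle b\rangle$. In
$m+12$ disjoint subarcs choose the endpoints of pairs of elements of $\ker\hol$
with crossing axes. By ping-pong, $b$ and high powers of these elements
generate a Schottky group. Its quotient contains an orientable subsurface of
genus $m+12$, with one boundary circle and with fundamental group in
$\ker\hol$. It also contains, disjoint from this subsurface, a lift of $b$ of
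degree one.

By Scott's theorem \cite{scott}, a compact subset of a cover with finitely
generated group embeds in an intermediate finite cover $S_1\to S_0$. If the
degree is odd, put $S=S_1$. Otherwise cut $S_1$ along the lift of $b$, cut
$S_0$ along $b$, and glue them crosswise to get $S$.

As $\chi(S)$ is odd, the complement of our subsurface is non-orientable. By
the classification of surfaces, two of the handles can then be regarded as
Klein bottle summands with the same meridians $c_1,c_2$. The summands can be
listed in any order, after conjugating their generators.
\fine

\section{Permutations of the frame bundle}

We normalize the metric of $M$ so that $\rho=s\omega$ with $s=\pm1$. Let $F$ be
the unitary frame bundle. It has dimension 8, and we give it its natural
$\U(2)$-invariant metric and probability measure. Let $\vartheta$ be the
$\C^2$-valued solder form, $\varpi$ the connection form, and
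$\alpha=\ii\operatorname{tr}\varpi$. Then
\begin{equation}\label{structure}
d\vartheta=-\varpi\wedge\vartheta,\qquad d\alpha=s\,\vartheta^*\omega_0 .
\end{equation}
For $v\in\C^2$ let $B(v)$ be the horizontal vector field with
$\vartheta(B(v))=v$. It preserves the measure. The bracket $[B(v),B(w)]$ is
vertical and is given by the curvature, which has type $(1,1)$. So $B$ extends
to an equivariant homomorphism from $\hat\n$ to the divergence-free vector
fields.

From now on $\eps>0$ is small, and
$$r=\eps^5,\qquad\delta=\eps^{600}=r^{120}.$$
Constants $C,c>0$ do not depend on $\eps$. For smooth objects, $O(t)$ means
that each derivative is bounded by a constant times $t$.

Put $B_\eps=\eps^jB$ on $\n_j$. For $g=\exp(Y)k\in G$, with $Y$ of degree
$<600$, let $R_g(p)=p\cdot g$ be the time one flow of $B_\eps(Y)$, followed by
right translation by $k$. These maps preserve the measure. By the
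Campbell-Hausdorff formula,
\begin{equation}\label{almost}
(p\cdot g)\cdot g'=p\cdot(gg')+O(\delta)
\end{equation}
for $g,g'$ in a compact set.

For every large $n$, $F$ can be cut into $n$ pieces of equal measure and
diameter at most $Cn^{-1/8}$ \cite{gl}. We take $n$ of the order of
$\delta^{-8}$, of either parity, so that the diameters are at most $\delta$.
Let $X\subset F$ contain one point of each piece. A ball of small radius
$t\geq2\delta$ contains at least $ct^8n$ points of $X$. We also fix a maximal
$r$-separated set $\{q_i\}\subset F$.

Permutations of $X$ act on the right, and we put
$|\sigma|=\max_x d(x,x\sigma)$. If $|\sigma|$ is small, the short geodesics
from $x$ to $x\sigma$ form a cycle. Its class in $H_1(F,\Z)$ is the \emph{flux}
of $\sigma$. The flux is additive. It is unchanged under conjugation by a
permutation close to one of the maps $R_g$, since these are isotopic to the
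identity.

\begin{lemma}\label{fragment}
An even permutation $\sigma$ with zero flux and $|\sigma|=O(r^{12})$ is a
product of four commutators of permutations of displacement $O(r)$.
\end{lemma}
\dimo
Cut $F$ into cells $Q_i$ with $B(q_i,r/2)\subset Q_i\subset B(q_i,r)$, whose
boundaries lie in the spheres of radii $r/2$ and $r$ about the centres. Each
cell contains at least $cr^8n$ points of $X$. Only $O(r^{11}n)$ points change
cell under $\sigma$. Let $n_{ij}(\sigma)$ count the points sent from $Q_i$ to
$Q_j$.

The chain $\sum n_{ij}(\sigma)[q_i,q_j]$ is a null-homologous cycle with
$O(r^{11}n)$ edges. We claim that it is the formal boundary of $O(r^9n)$
triples $[q_i,q_j,q_k]$ of diameter $O(r)$. Fix a fine triangulation of $F$,
independent of $\eps$. At the cost of two triangles per edge, we move the cycle
into the 1-skeleton. There it bounds $O(r^{11}n)$ triangles, because the
simplicial boundary map has a $\Z$-linear right inverse on its image.
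Subdivide all these triangles regularly into $O(r^{-2})$ triangles of diameter
$O(r)$, and move each vertex to the centre of its cell. Each original edge has
become a path with $O(r^{-1})$ edges and diameter $O(r)$, and we fill the
difference by a fan. This proves the claim.

Since $r^9n\ll r^8n$, there are enough points in each cell for all the disjoint
choices that follow. Realize the triples by disjoint 3-cycles with points in
the corresponding cells, and let $\tau$ be their product. Then
$n_{ij}(\tau)-n_{ij}(\sigma)$ is symmetric in $i,j$. A 3-cycle with two points
in $Q_i$ and one in $Q_j$ contributes 1 to both $n_{ij}$ and $n_{ji}$. Adding
such cycles to $\tau$, we make the difference non-negative for $i\neq j$. Now
choose a product $\tau'$ of disjoint cycles of the same kind, on points that
do not change cell under $\sigma$, so that $\tau'\sigma$ and $\tau$ have the
same numbers $n_{ij}$. It follows that $\tau'\sigma=\lambda\tau\lambda'$, where
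$\lambda$ and $\lambda'$ preserve every cell. Thus
$$\sigma=\tau'^{-1}\,(\lambda\tau\lambda^{-1})\,\mu,\qquad\mu=\lambda\lambda'.$$

The permutation $\mu$ is even, so it is odd on an even number of cells. Take a
spanning tree of the graph which joins cells with centres within $3r$. It has a
set of edges whose mod 2 boundary consists of exactly these cells. For each
such edge take one transposition in each of its two cells, all of them
disjoint, and let $\mu'$ be the product. Then $\mu\mu'$ is even on each cell.

Each of $\tau'^{-1}$, $\lambda\tau\lambda^{-1}$, $\mu\mu'$, $\mu'$ is now a
product of even permutations of disjoint sets of diameter $O(r)$. An even
permutation of a finite set is a commutator of permutations of that set
\cite{ore}.
\fine

Let $W$ be a word in which each letter occurs twice. Suppose that $W=1$ is
satisfied by permutations which move the projections to $M$ by $O(\eps)$. Each
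$x\in X$ then traces a small closed polygon in $M$. Filling these polygons by
small discs, we get a mod 2 cycle. We call its class
$\langle W\rangle\in H_2(M,\Z_2)$. If $W=1$ and $W'=1$, then
$\langle WW'\rangle=\langle W\rangle+\langle W'\rangle$.

\begin{lemma}\label{classes}
\begin{itemize}
\item[(a)] A class in $H_1(F,\Z)$ whose real image has norm $O(\delta n)$ is
the flux of a permutation of displacement $O(r^{12})$.
\item[(b)] The image in $H_2(M,\Z_2)$ of any class of $H_2(F,\Z)$ equals
$\langle W_3\rangle$, for a solution of $W_3=1$ of displacement $O(r)$.
\end{itemize}
\end{lemma}
\dimo
(a) The class is a sum of $O(\delta n)$ loops from a fixed finite list. Follow
them by disjoint cycles with steps $O(r^{12})$. This uses $O(r^{108}n)$ points,
while each ball of radius $r^{12}$ contains at least $cr^{96}n$.

(b) Only finitely many classes have to be considered. Represent one by a smooth
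map $Z\to F$, with $Z$ connected, oriented and of genus $h\geq1$. A cycle of
length $2h-1$ is a commutator, so $Z$ is a $(2h-1)$-fold cover of the square
torus, totally ramified over one point. Subdivide $Z$ into $O(r^{-2})$ squares
with images of diameter $O(r)$, and identify the squares with distinct nearby
points of $X$. Let $a_9,b_9$ send each square to its right and upper neighbour,
and fix the other points of $X$. Their commutator is a cycle of length $2h-1$
around the ramification point. Its inverse is a commutator $[a_{10},b_{10}]$
of permutations of the same squares. Away from the ramification point the
non-constant polygons are the dual squares of $Z$, so we get the class of $Z$.
\fine

Let $X_i=X\cap B(q_i,2r)$. These sets fall into $m_0$ families of disjoint
sets, with $m_0$ independent of $\eps$. We recall the existence of expanders
\cite{hlw}. There are $m_1$ and $C$ such that every finite set has $m_1$
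permutations $\sigma_j$ with
$\sum_x|v(x)|^2\leq C\sum_{j,x}|v(x\sigma_j)-v(x)|^2$ for all functions $v$ of
mean zero. We fix $S$ and $\Gamma$ as in lemma \ref{cover}, with $m=m_0m_1$.

An action of $\Gamma$ on $X$ defines an $n$-fold covering $\Sigma\to S$,
namely the quotient of $X\times\tilde S$ by $(x,az)\sim(xa,z)$.

\begin{lemma}\label{map}
Suppose that $d(xa,x\cdot\hol(a))=O(r)$ for all $x$ and all generators $a$.
Then there is a smooth map $P:X\times\tilde S\to F$ such that
\begin{equation}\label{P}
P(x,az)=P(xa,z)\,\kappa(a)^{-1},\qquad dP=B_\eps(\A)+O(r),
\end{equation}
and $P(x,z)=x+O(\eps)$ for $z$ in a compact set. Its projection is a totally
real immersion $\Sigma\to M$ in the class $\langle W_1W_2W_3W_4\rangle$. The
value of $w_2(M)$ on this class is $n$ mod 2.
\end{lemma}
\dimo
Embed $F$ equivariantly in an orthogonal representation of $\U(2)$. Take a
compactly supported function $\chi\geq0$ on $\tilde S$ whose
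$\Gamma$-translates add up to 1. Let $P(x,z)$ be the point of $F$ nearest to
$$\sum_{a\in\Gamma}\chi(a^{-1}z)\,\bigl((xa)\cdot D(a^{-1}z)\bigr)\,
\kappa(a)^{-1}.$$
This is equivariant. For $z$ in a compact set, \eqref{dev} and \eqref{almost}
show that each point being averaged is $x\cdot D(z)+O(r)$. This gives
\eqref{P}.

As $P^*\vartheta=\eps(\phi+O(\eps))$, the projection is a totally real
immersion. The lifts of the fundamental polygon of $S$ have images of diameter
$O(\eps)$, which identifies the class. Finally $TM$ pulls back to
$T\Sigma\otimes\C$, whose second Stiefel-Whitney number is
$w_1(\Sigma)^2\equiv\chi(\Sigma)\equiv n$.
\fine

\begin{prop}\label{action}
Given $\xi\in H_2(M,\Z_2)$ and $\eps$ small, one can choose $X$ and a
transitive action of $\Gamma$ such that
\begin{itemize}
\item[(a)] $d(xa,x\cdot\hol(a))$ is $O(r)$ for all generators, and $O(\delta)$
for the $e_i$ and $y_i$;
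\item[(b)] for every function $v$ on $X$, with mean $v_i$ on $X_i$,
$$\sum_i\sum_{x\in X_i}|v(x)-v_i|^2\leq
C\sum_{j>10}\sum_{x\in X}|v(xa_j)-v(x)|^2;$$
\item[(c)] $\langle W_1W_2W_3W_4\rangle=\xi$.
\end{itemize}
\end{prop}
\dimo
Take $n\equiv w_2(\xi)$ mod 2. We solve the four equations $W_i=1$ separately.

For $a=e_i,y_i$, Hall's marriage theorem gives a permutation such that the
image under $R_{\hol(a)}$ of the piece of $x$ meets the piece of $xa$. This is
Lax's approximation \cite{lax}. Since $\hol(e_1^2\cdots e_l^2)=1$, the
permutation $\sigma=e_1^2\cdots e_l^2$ has $|\sigma|=O(\delta)$. So its flux
has norm $O(\delta n)$.

We need this flux to be divisible by 2. Its image in $H_1(M,\Z)$ is divisible
by 2, because each $e_i$ has a flux in $M$. The Gysin sequences of
$F\to F/\SU(2)\to M$ give the exact sequence
\begin{equation}\label{gysin}
H_2(F,\Z_2)\to H_2(M,\Z_2)\xrightarrow{w_2}\Z_2\to H_1(F,\Z_2)\to H_1(M,\Z_2).
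\end{equation}
So there is nothing more to do if $w_2\neq0$. If $w_2=0$, we make the above
choices with $n/2$ pieces, cut each piece in half, and let the permutations act
in the same way on both halves. This doubles the flux.

By lemma \ref{classes}(a) we can now choose $c_1$ so that the even permutation
$\sigma y_1c_1y_1^{-1}c_1$ has zero flux and displacement $O(r^{12})$. Then
lemma \ref{fragment} solves $W_1=1$. Apply lemma \ref{map} with $c_2$ and the
remaining $a_j,b_j$ acting trivially. It shows that $w_2$ vanishes on
$\xi-\langle W_1\rangle$. By \eqref{gysin}, this class lifts to some
$\xi'\in H_2(F,\Z_2)$.

Choose $c_2$ by lemma \ref{classes}(a), with flux equal to the Bockstein of
$\xi'$ in $H_1(F,\Z)$. Then $y_2c_2y_2^{-1}c_2$ is even and has zero flux, and
lemma \ref{fragment} solves $W_2=1$. Let $Z$ and $Z'$ be the flux cycles of
$c_2$ and $y_2c_2y_2^{-1}$. If we treat $y_2c_2y_2^{-1}$ as a single letter,
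the polygons of $W_2$ are small in $F$. They form an integral chain with
boundary $Z+Z'$. There is an isotopy from the identity to $R_{\hol(y_2)}^{-1}$
which moves projections to $M$ by $O(\eps)$, and it gives a chain with boundary
$Z-Z'$. The sum of the two chains has boundary $2Z$, and its mod 2 class
projects to $\langle W_2\rangle$. This class has the same Bockstein as $\xi'$.
Hence $\xi-\langle W_1\rangle-\langle W_2\rangle$ comes from $H_2(F,\Z)$, and
lemma \ref{classes}(b) realizes it as $\langle W_3\rangle$.

For $j>10$ put $b_j=1$, so that $W_4=1$ and $\langle W_4\rangle=0$. For each
family of disjoint sets $X_i$, let $m_1$ of these $a_j$ act as expanders on its
members and fix the other points. This gives (b). It also gives transitivity,
since $F$ is connected.
\fine

We fix this action. The surface $\Sigma$ is connected. It is non-orientable,
because the orientation-preserving elements $a_j$ already act transitively.

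\section{Totally real surfaces in K\"ahler-Einstein surfaces}

Let $u:\Sigma\to M$ be a totally real immersion. Following \cite{ghigi}, let
$\Omega_u$ be the unit section of $u^*K_M$ which is real on the tangent planes.
It is defined up to sign, so the formula
$\nabla\Omega_u=\ii\gamma_u\otimes\Omega_u$ defines a real 1-form on $\Sigma$.
The curvature of $K_M$ is $\ii\rho$, hence
\begin{equation}\label{formula}
d\gamma_u=u^*\rho=s\,u^*\omega .
\end{equation}
If $u$ is Lagrangian, then $\gamma_u=\omega(\vec H,\cdot)$. Therefore $u$ is
minimal Lagrangian if and only if $\gamma_u=0$. If $\Omega$ is a unit section
with connection form $\beta$, and its restriction to the tangent planes has
argument $\Theta$ mod $\pi$, then
\begin{equation}\label{gauge}
\gamma_u=\beta-d\Theta .
\end{equation}

\begin{prop}\label{approx}
There is a map $P'=P+O(\eps^3)$, equivariant as in \eqref{P}, whose projection
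$u:\Sigma\to M$ satisfies
\begin{equation}\label{small}
\gamma_u=d\theta+s\eps^2\eta,\qquad\theta=O(\eps^3),\quad\eta=O(\eps^3).
\end{equation}
\end{prop}
\dimo
By \eqref{structure}, $\vartheta([B(v),B(w)])=0$ and
$\alpha([B(v),B(w)])=-s\omega_0(v,w)$. It follows that $\alpha$ vanishes on
$B(\n_3)$, as it does on $B(\n_1)$. The real 1-form $\alpha(B\A_2)$ is coexact.
It is also closed, because $\phi^*\omega_0=0$, so it is zero. Thus
$$P^*\vartheta=\eps\phi+\eps^3\psi+O(\eps^4),\qquad
P^*\alpha=\eps^4\beta+O(\eps^5),$$
where $\psi=\vartheta(B\A_3)$ and $\beta=\alpha(B\A_4)$ are evaluated at $P$.
These are coexact forms on $S$. Their values lie in the flat bundles with
fibres $\C^2\otimes V$ and $V$, for a finite-dimensional $\U(2)$-invariant
space $V$ of real functions on $F$. We write $d_S$ for differentiation with the
point of $F$ held fixed. After evaluation at $P$, it differs from $d$ by
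$O(\eps)$.

Define the $V$-valued function $e$ by
$(\phi+t\psi)^*\Im\Omega_0=t\,e\,\phi^*\Omega_0+O(t^2)$. Since $\psi$ is
coexact and $\phi$ is coclosed, $e$ is orthogonal to the parallel sections, as
in lemma \ref{flat}. So we can solve $\Delta_Sf=-e$. Let $Y$ be the vector
field dual to $Y^\flat=s\beta+d_Sf$, and put $w=\ii\phi(Y)$. Then
$$\omega_0(w,\phi)=-Y^\flat,\qquad
d_S\bigl(\Im\Omega_0(w,\phi)\bigr)=(\operatorname{div}Y)\,\phi^*\Omega_0
=-e\,\phi^*\Omega_0 .$$

Evaluate $w$ at $P$, let $P_t$ be obtained from $P$ by the flow of $B(w)$, and
put $P'=P_{\eps^3}$. By \eqref{structure},
$$\partial_tP_t^*\vartheta=dw+(P_t^*\varpi)w,\qquad
\partial_tP_t^*\alpha=s\,\omega_0(w,P_t^*\vartheta),$$
and $P_t^*\varpi=O(\eps)$. Therefore
\begin{align*}
P'^*\vartheta&=\eps\bigl(\phi+\eps^2(\psi+d_Sw)+O(\eps^3)\bigr),\\
P'^*\alpha&=\eps^4(\beta-sY^\flat)+O(\eps^5)=-s\eps^4df+O(\eps^5).
\end{align*}
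The frame $P'$ determines a unit section of $u^*K_M$ with connection form
$P'^*\alpha$. By the first line, its argument on the tangent planes is
$\Theta=\eps^2(e+\operatorname{div}Y)+O(\eps^3)=O(\eps^3)$. Now apply
\eqref{gauge}.
\fine

\section{The Laplacian of the approximate solution}

The $L^p$ norms on $\Sigma$ are taken with respect to the area of $g_0$,
normalized to have mass 1. For a function $v$ on $\Sigma$ we put
$\En(v)=\eps^{-1}\|dv\|_2$. Fix a fundamental polygon $\Pi\subset\tilde S$ for
$\Gamma$, and let $\bar v(x)$ be the mean of $v$ on $\{x\}\times\Pi$. We regard
$\bar v$ as a step function, either on $\Sigma$ or on $F$. The Poincar\'e
inequality on a fixed compact domain of $\tilde S$ gives
\begin{equation}\label{poincare}
\|v-\bar v\|_2+\|\bar v(\,\cdot\,a)-\bar v\|_2\leq C\eps\,\En(v)
\end{equation}
for each generator $a$.

\begin{lemma}\label{smoothing}
For small $\tau$ there are integral operators $A_\tau$ on $F$, independent of
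$\eps$ and with kernels bounded by $C\tau^{-9}$, such that
$$\|\bar v-A_\tau\bar v\|_2\leq C\tau\,\En(v)\qquad
\text{when }\tau\geq\eps^{1/2}.$$
Moreover $\|\bar v\circ R_k-\bar v\|_2\leq C\eps^{1/2}\En(v)$ for $k\in\U_\pm$.
\end{lemma}
\dimo
Assume $\En(v)=1$. For a measure-preserving map $T$ of $F$, put
$\nu(T)=\|\bar v\circ T-\bar v\|_2$. Then $\nu(TT')\leq\nu(T)+\nu(T')$.

Suppose that $T$ is within $r/2$ of $R_{\hol(a)}$, where $a$ is 1,
$e_i^{\pm1}$ or $y_i^{\pm1}$. If $p$ lies in the piece of $x$, and $T(p)$ in
the piece of $x'$, then $x'$ and $xa$ belong to a common $X_i$. Compare both
values of $\bar v$ with its mean on $X_i$. Proposition \ref{action}(b) and
\eqref{poincare} give $\nu(T)\leq C\eps$.

The elements $\hol(e_i),\hol(y_i)$ generate $\hol(\Gamma)$. Consider a word $g$
of length $\ell\leq\eps^{-1/2}$ in them. The dilation of $N$ by $1/\ell$ takes
all its subwords into a fixed compact set, so \eqref{almost} applies to them
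with $\ell\eps$ in place of $\eps$. The maps given by the letters are
$(1+C\eps)$-Lipschitz. Hence their composition is within
$C\ell(\ell\eps)^{600}\ll r$ of $R_g$, and $\nu(R_g)\leq C\ell\eps$. Let $U$ be
a compact neighbourhood of $\U_\pm$ in $G$, containing $\exp w$ for all
$w\in\C^2$ with $|w|\leq1$. Lemma \ref{dense}, with $t=\delta$, now gives
$$\nu(R_g)\leq C\eps^{1/2}\qquad\text{for } g\in U .$$

Next let $h=\exp w$ with $|w|\leq1$. By density, we can write
$g_{j-1}h=h_jg_j$ inductively, with $g_0=1$, $g_j\in U$, and $h_j$ in a fixed
finite subset of $\hol(\Gamma)$. The map $T_j=R_{g_j}^{-1}R_hR_{g_{j-1}}$ is
within $O(\delta)$ of $R_{h_j}$, so $\nu(T_j)\leq C\eps$. Since
$R_h^L=R_{g_L}T_L\cdots T_1$, we get $\nu(R_h^L)\leq C(L\eps+\eps^{1/2})$. In
other words, the time one flow $\Phi_w$ of $B(w)$ satisfies
$$\nu(\Phi_w)\leq C(|w|+\eps^{1/2})\qquad\text{for all }w\in\C^2.$$

Fix a unit vector $w_0$, and let $A_\tau\bar v$ be the mean of $\bar v\circ T$
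over the maps
$$T=[\Phi_{tw_0},\Phi_{\tau\ii w_0}]\circ\Phi_w\circ R_{\exp Z},\qquad
Z\in\mathfrak{su}(2),\quad |Z|,|w|,|t|\leq\tau .$$
All of them have $\nu(T)\leq C\tau$. Fix $p$, and regard $T(p)$ in a chart as a
function of $(Z,w,\tau t)$. Its differential is within $O(\tau)$ of a constant
isomorphism, because $\alpha([B(w_0),B(\ii w_0)])=-s\neq0$. The domain is
convex, so this function is injective, with Jacobian bounded below. The domain
has volume $c\tau^9$, which gives the bound on the kernel.
\fine

Let $g'$ be any metric on $\Sigma$ with
$\|g'-g_0\|_{C^{1,1/2}}\leq\eps^{1/2}$, and put
$\Delta'=\eps^{-2}\Delta_{g'}$. Our Laplacians are non-positive. On $F$ put
$\Delta_F=\sum_1^4B(w_i)^2$, for a real orthonormal basis $\{w_i\}$ of $\C^2$.

\begin{lemma}\label{limit}
\begin{itemize}
\item[(a)] $\|v\|_\infty\leq C\bigl(\|v\|_2+\|\Delta'v+sv\|_\infty\bigr)$.
\item[(b)] Let $\eps\to0$, and let $v_\eps$ and $\Delta'v_\eps$ be bounded in
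$L^2$. Along a subsequence, $\bar v_\eps$ converges in $L^2(F)$ to a
$\U_\pm$-invariant function $v$. For every smooth $\U_\pm$-invariant function
$\zeta$ on $F$,
$$\int_\Sigma(\Delta'v_\eps)\,\zeta\circ P\longrightarrow
\frac12\int_Fv\,\Delta_F\zeta .$$
\end{itemize}
\end{lemma}
\dimo
(a) We use Moser's iteration. By \eqref{poincare} and lemma \ref{smoothing},
every function $f$ satisfies
$$\|f\|_2\leq C\tau\,\En(f)+C\tau^{-9}\|f\|_1,\qquad\eps^{1/2}\leq\tau\leq c.$$
The function $f=\max(|v|,\|\Delta'v+sv\|_\infty)$ satisfies $-\Delta'f\leq2f$
weakly. Testing with $f^{2p-1}$ gives $\En(f^p)^2\leq Cp\|f^p\|_2^2$ for
$p\geq1$. Apply the inequality above to $f^p$, with $\tau$ a small multiple of
$p^{-1/2}$. For $p\leq\eps^{-1/2}$ we find
$\|f\|_{2p}\leq(Cp^5)^{1/p}\|f\|_p$. By iteration, $\|f\|_p\leq C\|f\|_2$ for
some $p\geq|\log\eps|$. The local estimate for subsolutions, on discs of fixed
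$g_0$-radius, gives $\|f\|_\infty\leq Cn^{1/p}\|f\|_p$. Finally $n^{1/p}$ is
bounded, since $n$ is bounded by a power of $1/\eps$.

(b) Integration by parts shows that $\En(v_\eps)$ is bounded. The operators
$A_\tau$ are compact, so lemma \ref{smoothing} gives the convergence and the
invariance. Since $\En(\zeta\circ P)$ is bounded too, we can replace $g'$ by
$g_0$ in the Dirichlet pairing, with an error tending to 0. By \eqref{P}, and
because $\A$ is coclosed,
$$\eps^{-2}\Delta_{g_0}(\zeta\circ P)=
\sum_{i=1}^2\bigl(B(\phi(E_i))^2\zeta\bigr)\circ P+O(\eps),$$
where $E_1,E_2$ is an orthonormal frame. Now use \eqref{poincare} and
$P(x,z)=x+O(\eps)$. The limit is the mean over $\Pi$ of
$\sum_i\int_Fv\,B(\phi(E_i))^2\zeta$. The quadratic form
$w\mapsto\int_Fv\,B(w)^2\zeta$ is $\SU(2)$-invariant, so it equals
$\frac14|w|^2\int_Fv\,\Delta_F\zeta$.
\fine

Put $\K=\{f\in C^\infty(M):\Delta_Mf=-2sf\}$. This space is zero if $s=-1$. If
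$s=1$, the theorem of Lichnerowicz and Matsushima \cite{futaki} says that
$-\Delta_M$ has no eigenvalue in $(0,2)$, and that $J\nabla f$ is a Killing
field for $f\in\K$.

\begin{lemma}\label{spectrum}
Let $v\in L^2(F)$ be non-zero and $\U_\pm$-invariant, with
$\frac12\Delta_Fv=-\lambda v$ in the sense of distributions. Then
$\lambda\geq0$. If $s=1$ and $\lambda\leq1$, then either $\lambda=0$ and $v$ is
constant, or $\lambda=1$ and $v\in\K$.
\end{lemma}
\dimo
Expand $v$ in Fourier series on the circle bundle $F/\U_\pm\to M$. The
coefficients are sections of $K_M^j$ with $j$ \emph{even}, and $-\Delta_F$ acts
on them as $\nabla^*\nabla$. So they are smooth, and $\lambda\geq0$. The
curvature of $K_M^j$ is $\ii js\omega$, so the Bochner-Kodaira formula in
complex dimension 2 gives $\nabla^*\nabla\geq2|j|$. If $\lambda\leq1$, only
$j=0$ can occur, and $v$ is a function on $M$.
\fine

With an orientable model the weights $j=\pm1$ would also occur. Holomorphic
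sections of $K_M^{-1}$ would then give further solutions with $\lambda=1$.

\begin{prop}\label{inverse}
Let $\mathcal X\subset C^{3,1/2}(\Sigma)$ be the space of functions which are
$L^2$-orthogonal to $f\circ u$ for all $f\in\K$. For small $\eps$ the map
$$\mathcal X\oplus\K\to C^{1,1/2}(\Sigma),\qquad
(v,f)\mapsto\Delta_{g'}v+s\eps^2v-\eps^2f\circ u$$
is invertible, and its inverse has norm at most $C\eps^{-2}$.
\end{prop}
\dimo
We claim that $\|v\|_\infty+|f|\leq C\|\Delta'v+sv-f\circ u\|_\infty$.
Otherwise there is a sequence $\eps\to0$ along which the left side is 1 and the
norm on the right tends to 0. Lemma \ref{limit}(b) gives limits $v,f$ with
$\frac12\Delta_Fv+sv=f$ and $v\perp\K$. Pairing with $f$ shows that $f=0$, and
then $v=0$ by lemma \ref{spectrum}. So $\|v_\eps\|_2\to0$, and
$\|v_\eps\|_\infty\to0$ by lemma \ref{limit}(a). This is a contradiction.

The image of $u$ is $O(\eps)$-dense in $M$, so $f\mapsto f\circ u$ is injective
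on $\K$. Hence our map has index zero. The claim and the local Schauder
estimates complete the proof.
\fine

\section{Minimal Lagrangian surfaces in K\"ahler-Einstein surfaces}

We now use \eqref{formula} to reduce the equation $\gamma=0$ to a scalar one,
and solve it near the immersion $u$ of proposition \ref{approx}.

\medskip
\dimo[ of theorem \ref{I}]
We use on $M$ the metric $\eps^{-2}g$. It has K\"ahler form
$\omega_\eps=\eps^{-2}\omega$ and Einstein constant $s\eps^2$. The immersion
$u$ induces the metric $g_0+O(\eps^2)$, and all its covariant derivatives are
bounded. By \eqref{formula} and \eqref{small}, $u^*\omega_\eps=d\eta$.

Let $\lambda$ be the Liouville form of $T^*\Sigma$. There is a local
diffeomorphism $\Psi$ from a disc bundle of fixed radius in $T^*\Sigma$ to $M$,
which extends $u$, has uniformly bounded derivatives, and satisfies
$$\Psi^*\omega_\eps=d\eta-d\lambda .$$
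Here forms on $\Sigma$ are pulled back to $T^*\Sigma$. This is proved like
Weinstein's theorem. Take the Lagrangian planes nearest to $J\,du(T\Sigma)$,
identify them with $T^*\Sigma$ by means of $\omega_\eps$, and exponentiate. The
two closed forms then agree at the points of the zero section, and Moser's
argument with the radial homotopy makes them equal. All these steps are local
on $\Sigma$, so the bounds are uniform.

Extend $\Omega_u$ by parallel transport along the rays of the fibres. Its
connection form is $\gamma_u-s\eps^2\lambda$. Indeed, both forms have
differential $\Psi^*\rho$, vanish on the radial vector field, and restrict to
$\gamma_u$ on the zero section.

For a small function $h$, the immersion $u_h=\Psi\circ(\eta+dh)$ is Lagrangian.
Let $\Theta(h)$ be the small argument of the extended section on its tangent
planes. It is a smooth function of the 1-jet of $\eta+dh$, and it vanishes when
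this jet does. By \eqref{gauge} and \eqref{small},
\begin{equation}\label{scalar}
\gamma_{u_h}=-d\,Q(h),\qquad Q(h)=\Theta(h)+s\eps^2h-\theta,\qquad
Q(0)=O(\eps^3).
\end{equation}

Let $g_h$ be the metric induced by $u_h$. The variation of $u_h$ in the
direction $v$ is $J\nabla v+Y_v$, where $Y_v$ is tangent and depends linearly
and boundedly on $dv$. The normal part changes $\gamma$ by
$-d(\Delta_{g_h}v+s\eps^2v)$, see \cite{oh,lp}. The tangent part changes it by
a Lie derivative. Hence
\begin{equation}\label{linear}
DQ_h(v)=\Delta_{g_h}v+s\eps^2v+Y_v\,Q(h).
\end{equation}
There is no constant of integration, because both sides are differential
operators in $v$.

For $0\leq t\leq1$ consider the equation
\begin{equation}\label{path}
Q(h)-\eps^2f\circ u_h=(1-t)\,Q(0)
\end{equation}
in the ball of radius $\eps^{2/3}$ in $\mathcal X\oplus\K$. In this ball
proposition \ref{inverse} applies to $g'=g_h$. A function $f\in\K$ has
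derivatives $O(\eps|f|)$ in the rescaled metric. So at a solution of
\eqref{path} we have $\|dQ(h)\|_{C^{1,1/2}}\leq C\eps^3$. By \eqref{linear},
the differential of the left side of \eqref{path} then differs from the
operator of proposition \ref{inverse} by at most $C\eps^3$ in norm. It is
therefore invertible, with inverse bounded by $C\eps^{-2}$.

The implicit function theorem continues the solution $(0,0)$ at $t=0$ to a
curve of solutions, of speed at most $C\eps^{-2}\|Q(0)\|\leq C\eps$. This curve
cannot reach the boundary of the ball, so it extends to $t=1$. We obtain $h$
and $f$ with
$$Q(h)=\eps^2f\circ u_h,\qquad\|h\|_{C^{3,1/2}}\leq C\eps ,$$
and $h$ is smooth by elliptic regularity.

By \eqref{scalar}, the mean curvature of $u_h$ is
$\eps^2J\nabla(f\circ u_h)$. The Killing field $J\nabla f$ does not change the
area, so the first variation formula gives $\int|\nabla(f\circ u_h)|^2=0$.
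Therefore $\gamma_{u_h}=0$, and $u_h$ is minimal Lagrangian. It is homotopic to
the projection of $P$. By lemma \ref{map} and proposition \ref{action}(c), it
represents the given class.
\fine

\dimo[ of theorem \ref{II}]
Take the immersions $u_h$ just found, and let $\eps\to0$. For the metric $g$,
their area element is $\eps^2(1+O(\eps))$ times that of $g_0$. So the area is
at least $c\eps^2n$, which tends to infinity. For $z\in\Pi$, the tangent plane
at $(x,z)$ is within $O(\eps)$ of the image of $\phi(T_z\tilde S)$ under the
frame $x$. The sets $X$ become equidistributed in $F$. Hence, uniformly in $z$,
these planes become equidistributed in the bundle of Lagrangian planes.

By Oh's criterion \cite{oh}, Hamiltonian stability means that the first
positive eigenvalue of the Laplacian of the induced metric is at least $s$.
This is automatic if $s=-1$, so let $s=1$. A function $f\in\K$ has
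$J$-invariant Hessian. Its trace on a Lagrangian plane is therefore
$\frac12\Delta_Mf=-f$, so $f\circ u_h$ is an eigenfunction with eigenvalue 1.
An eigenfunction with eigenvalue in $(0,1)$ is orthogonal to these functions
and to the constants. Suppose such eigenfunctions, of norm 1, exist along a
sequence $\eps\to0$. Lemma \ref{limit}(b) then gives a $\U_\pm$-invariant
eigenfunction of $-\frac12\Delta_F$, of norm 1 and eigenvalue at most 1, which
is orthogonal to $\K$ and to the constants. This contradicts lemma
\ref{spectrum}.
\fine

\end{document}
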